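\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\I}{\mathcal I}
\newcommand{\ep}{\epsilon}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf THE NEWTONIAN POTENTIAL AT TWO LOOPS:\\[4pt]
THE NEXT QUANTUM CORRECTION}\\[20pt]
ABSTRACT
\end{center}
\begin{quote}\small
The long-range quantum correction to the attraction of two masses is known at
order $G^2\hbar$. I calculate the next term, of order $G^3\hbar/r^4$, for slowly
moving spinless bodies of any mass ratio. It contains a logarithm like that of
the Lamb shift and a constant, and both are obtained in closed form. The shift
in the energy of a circular orbit is given as a coordinate-independent
application.
\end{quote}

At long distances the quantum effects of gravity come from massless gravitons,
whose couplings are fixed by general relativity. They can therefore be
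predicted without knowing the theory at the Planck scale. Donoghue [1] made this
point with the $G^2\hbar/r^3$ correction to Newton's potential. His coefficient
referred to a particular definition of the potential. The full scattering
amplitude gives $-41G^2\hbar m_1m_2/10\pi c^3r^3$ [2, 3], and the dependence on
velocity is now known exactly [4, 5].

These results are all of order $G^2$. In a bound orbit $v^2\sim GM/r$, so the
first velocity correction is incomplete without the term of order
$G^3\hbar/r^4$. That term belongs to the two-loop amplitude, one order in
$\hbar$ beyond the classical part found in [4]. I know of no previous
calculation of it, and I derive it here. The results are Eqs.~(\ref{V}) and
(\ref{circ}).

The theory is
\begin{equation}
S=\frac1{16\pi G}\int d^4x\sqrt{-g}\,R-m_1\int d\tau_1-m_2\int d\tau_2 .
\end{equation}
Curvature-squared terms give only contact forces, while tidal and
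curvature-cubed terms begin at $1/r^6$. I keep the part of the energy linear in
$\hbar$, for angular momentum $J\gg\hbar$. I write $M=m_1+m_2$, $\mu=m_1m_2/M$,
$\nu=\mu/M$, and set $G=c=\hbar=1$ until the end.

The plan is to avoid two-loop diagrams. I first show that the missing
coefficient can be read off from a light particle falling radially in the
Schwarzschild metric. I then sum the zero-point modes of that metric,
renormalize the sum, and restore the mass ratio.

Gravitons of two frequency ranges contribute, and I separate them by the method
of regions [6]. Those with $\omega\sim1/r$ give a potential. Those with
$\omega\sim v/r$ resolve the orbit and will be added at the end. In both ranges
each mode is weighted by $\omega^s$, and $s$ is continued to zero.

Take one mass very small. Let $y=M/r$ and $f=1-2y$, let $E$ be the energy per
unit mass, and let dots and primes mean $d/d\tau$ and $\partial_r$. The modes
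with $\omega\sim1/r$ add $\int L\,d\tau$ to the action per unit mass, where
$r^{2+s}L$ is a power series in $y$ and the velocities. Total derivatives remove
the dependence on $J$, and nothing can remain at $M=0$. Hence
\begin{equation}
\pi L=F(E)\frac M{r^3}+B\frac{M^2}{r^4}+\cdots . \label{normal}
\end{equation}
The real part of the one-loop phase shift, Eq.~(5.12) of [4], is infrared
finite and fixes
\begin{equation}
F=\frac{E(2E^2-1)(6E^2-7)\operatorname{arccosh}E}{(E^2-1)^{3/2}}
-\frac{18E^4-49E^2+1}{30(E^2-1)}
=\frac{41}{10}+\frac{193}{15}(E^2-1)+\cdots .
\end{equation}
The unknown is $B$.

For radial motion $\dot r^2=E^2-f$ and $\ddot r=-M/r^2$. Expand
$2\pi r^{2+s}L=\sum L_{ij}\dot r^{2i}y^j$ and call $i+j$ the order of a term.
The total derivatives of second order are those of $\dot r^3r^{-1-s}$ and
$M\dot r\,r^{-2-s}$. Both drop out of
\begin{equation}
\I[L]=L_{02}-\frac{L_{11}}{2+s}+\frac{3L_{20}}{(1+s)(2+s)} . \label{I}
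\end{equation}
Applied to (\ref{normal}), this gives
\begin{equation}
B=\tfrac12\I+\tfrac{193}6 . \label{B}
\end{equation}
So it suffices to find $\I$, in any gauge. Below I drop total derivatives and
terms beyond second order.

Part of $L$ comes from the mean change in the metric. Write the mean metric with
$g^{rr}=f-2\mathfrak m/r$ and $g_{tt}=-e^{2\delta}g^{rr}$, and define its sources
by $\mathfrak m'=\varrho$ and $rf\delta'=2\varrho+\vartheta$. Then
\begin{equation}
L_{\rm mean}=-\delta\Big(1+\frac{\dot r^2}f\Big)
+\mathfrak m\,\frac{f+2\dot r^2}{rf^2}.
\end{equation}
Constants of integration are scaleless and vanish. If $\varrho_j,\vartheta_j$
are the coefficients of $y^j$ in $2\pi r^{2+s}\varrho$ and
$2\pi r^{2+s}\vartheta$, then through first order in $s$
\begin{align}
\I[L_{\rm mean}]={}&(\tfrac16-\tfrac s{72})\varrho_2
+(\tfrac16+\tfrac s{36})\varrho_1+(\tfrac13-\tfrac{17s}{18})\varrho_0\nonumber\\
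&+(\tfrac14-\tfrac s{16})\vartheta_2+(\tfrac13+\tfrac s{72})\vartheta_1
+(\tfrac16+\tfrac{19s}{36})\vartheta_0 . \label{mean}
\end{align}

Next I need the vacuum fluctuations of one partial wave. Define
\begin{equation}
\lambda=l(l+1),\quad n=\tfrac12\lambda-1,\quad N=n+1,\quad k=nN,\quad
\ep=3/n,\quad\eta=1/N .
\end{equation}
For $l\ge2$ each parity is described by one canonically normalized field
obeying $-(f\partial_r)^2\Psi+V\Psi=\omega^2\Psi$ [7, 8], where
\begin{equation}
r^2V=f\,[\lambda+2(1-\lambda b)y+b_2y^2+\cdots]\equiv\lambda+V_1y+V_2y^2+\cdots .
\end{equation}
Here $(b,b_2)$ is $(4/\lambda,0)$ for odd parity and
$(\ep-\eta,\,12\ep+6\ep^2)$ for even parity. A minimally coupled scalar, which
will also be needed, has $(0,0)$. Write the regulated vacuum averages as
$2\pi\langle\omega^p\Psi^2\rangle=r^{-p-s}\sum_jw_j(p+s)y^j$. The square of a
mode obeys $[\partial_*^3-4(V-\omega^2)\partial_*-2(\partial_*V)]\Psi^2=0$,
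with $\partial_*=f\partial_r$. For $q=p+j$ this gives
\begin{align}
4(q+2)w_j(p+2)={}&(q+1)[4\lambda-q(q+2)]w_j(p)-4q(q^2-4-V_2)w_{j-2}(p)\nonumber\\
&+2(2q+1)[(q-1)(q+2)+V_1]w_{j-1}(p). \label{rec}
\end{align}
One starting value is needed for each $j$. The flat-space Bessel modes give
\begin{equation}
w_0(p)=\frac{\sqrt\pi\,\Gamma(-p/2)\,\Gamma(l+1+p/2)}
{2\,\Gamma(\frac{1-p}2)\,\Gamma(l+1-p/2)} . \label{w0}
\end{equation}
For the other two, put $\psi=\sqrt f\,\Psi$ and $z=r+(b-1)M$. Through order
$M^2$,
\[
\frac{d^2\psi}{dz^2}+\Big[\omega^2\Big(1+\frac{4M}z+\frac{(8+4b)M^2}{z^2}\Big)
-\frac\lambda{z^2}+\frac{(4\lambda-3)\beta M^2}{z^4}\Big]\psi=0,
\]
where $\beta=-[\lambda-1+\lambda b(2-3b)+b_2]/(4\lambda-3)$. In the variable
$z+\beta M^2/z$, with $\psi$ rescaled to keep this form, it becomes a Coulomb
equation with $\lambda$ shifted by $-(8+4b+2\beta)M^2\omega^2$. At imaginary
frequency $\xi$, the Coulomb Green function at coincident points is [9]
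\[
z\int_0^\infty\frac{d\alpha}{\sinh\alpha}\,e^{-2\xi z\coth\alpha-4M\xi\alpha}
I_{2l+1}\Big(\frac{2\xi z}{\sinh\alpha}\Big).
\]
Integrating with $-2\,d\xi/\xi^2$ gives the Coulomb value
$2\pi\langle\omega^{-2}\psi^2\rangle=z^2/\lambda+4Mz\hat\zeta-4M^2\zeta_3$,
where $\zeta_j=\sum_{i>l}i^{-j}$ and $\hat\zeta=\zeta_2/(2l+1)$. The change of
variable adds $3\beta M^2/\lambda$, and the shift of $\lambda$ adds
$(8+4b+2\beta)M^2\hat\zeta$. Returning to $\Psi$ and using (\ref{rec}) once,
\begin{align}
Y&\equiv w_1(-2)=2b/\lambda+4\hat\zeta,\nonumber\\
X&\equiv w_2(0)=\tfrac12(1-b^2+3\beta)
+\lambda[(4+2b+\beta)\hat\zeta-2\zeta_3]. \label{XY}
\end{align}
I also write $A=w_0(s)$, $Y_4=w_1(-4)$ and $a=w_0(s-6)$. The quantity $A$ has
an ultraviolet pole, $sA\to-1$. The quantity $a$ has an infrared pole when
$l=2$.

The odd modes are the simpler ones. In Regge--Wheeler gauge they enter through
the Kaluza--Klein replacement $d\theta^A\to d\theta^A+\mathcal A^A_adx^a$, where
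$x^a=(t,r)$. A particle without angular momentum does not couple to
$\mathcal A$, so only $L_{\rm mean}$ is present. The field $\mathcal A$ is a
massive vector in two dimensions. It is dual to the scalar with the lower signs
in the Lagrangian
$-\frac12r^{\pm2}[(\nabla\phi)^2+(\lambda-1\pm1)\phi^2/r^2]$, with
$\Psi=r^{\pm1}\phi$. The upper signs describe the ordinary scalar. The stress
tensor gives
\[
\varrho=\frac{\langle\omega^2\Psi^2\rangle}f
+\Big[\frac f4\langle\Psi^2\rangle'\mp\frac f{2r}\langle\Psi^2\rangle\Big]',
\qquad\vartheta=-\frac{\lambda-1\pm1}{r^2}\langle\Psi^2\rangle .
\]
By (\ref{rec}), $2\pi r^s\langle\Psi^2\rangle=A+(1+b)y+Xy^2$. In (\ref{mean})
the pole cancels, leaving
\begin{equation}
\I_\pm=-\tfrac18(\lambda-2)X+\tfrac1{24}(1+b)(3-5\lambda\mp6)
+\tfrac56(\lambda\pm1)-\tfrac5{12}. \label{odd}
\end{equation}
Up to terms of order $\lambda^{-2}$, these approach
\begin{equation}
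\Pi_+(\lambda)=\tfrac12\lambda+\tfrac{13}{24},\qquad
\Pi_-(\lambda)=\tfrac12\lambda-\tfrac{35}{24}. \label{Pi}
\end{equation}

For the even modes, Regge--Wheeler gauge has
$ds^2=(ge^h)_{ab}dx^adx^b+\rho^2d\Omega^2$, with $h$ traceless and
$\rho=r(1+K/2)$. Let $Z$ be the Zerilli function, and put $\Sigma=n+3y$,
$U=n/\Sigma$, $\Phi=\Sigma Z$ and $r_a=\nabla_ar$. The linear equations [8] can
be arranged as
\begin{gather}
\Sigma h_{ab}=r\nabla_a\nabla_b\Phi+2r_{(a}\nabla_{b)}\Phi-nKg_{ab},\qquad
\nabla^bh_{ab}=\nabla_aK,\nonumber\\
r\nabla_aK=h_{ab}r^b+\nabla_a\Phi,\qquad rK=P+NZ, \label{lin}\\
frZ'=f(1-U)Z+P,\qquad frP'=fU(P+\lambda Z)-oZ,\nonumber
\end{gather}
where $P=rf\Phi'/\Sigma$ and $o=\omega^2r^2$. The energy flux
$\lambda(\lambda-2)(\partial_tZ)^2/64\pi$ fixes the normalization. An angular
average of a bilinear equals $4/k$ times its value with $Z=\Psi$.

At each angle, the $ab$ Einstein equations are those of spherical gravity with a
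source. Through second order it is
\[
t^a{}_b=\tfrac14D^A(e^{-h}D_Ae^h)^a{}_b
-\delta^a_b\big[\tfrac12D^2\ln\rho+\tfrac1{16}\operatorname{tr}(D_Ah\,D^Ah)\big],
\]
where $D_A$ acts on the unit sphere. They imply
$\partial_a\mathcal M=(t_a{}^b-\delta_a^bt)\partial_b\rho$ for
$\mathcal M=\frac12\rho[1-(\nabla\rho)^2]$, and $\Box\rho^2=2+2t$. The average
of the first equation determines $\mathfrak m$, and that of the second then
determines $\delta$. With $\kappa=Kr^a\nabla_a\Phi$, the averaged bilinears that
occur are, by (\ref{lin}),
\begin{align*}
h_1&\equiv h_{ab}r^a\nabla^b\Phi=r\kappa'+2\kappa-(\nabla\Phi)^2-2nK^2,\\
h_2&\equiv Kh_{ab}r^ar^b=\tfrac12rf(K^2)'-\kappa,\qquad
\chi\equiv\tfrac12h^{ab}h_{ab}=[(rh_1)'-(\nabla\Phi)^2]/2\Sigma .
\end{align*}
Set aside the parts $\delta=-\chi/4$ and $\mathfrak m=-rf\chi/8$, which
contribute $\chi/8$ to $L$. Including the factor $4/k$, the rest has sources
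\begin{align}
k\varrho&=-\frac Nf(h_1+2h_2+\kappa+fK^2)
+\big[r\big(\tfrac12(\nabla\Phi)^2+2\kappa+\tfrac32fK^2-h_1-h_2\big)\big]',
\nonumber\\
k\vartheta&=-(\lambda+1)\chi+\big[r(2h_1+3h_2-\kappa-fK^2)\big]'. \label{src}
\end{align}

The even modes also act on the particle directly. Let $u^a$ be its velocity and
$e^a$ the outward unit normal to $u^a$. There are three effects. The expansion
of the proper time gives $\frac14h_{ue}^2-\frac18h_{uu}^2$. Transverse recoil
gives $-\lambda S^2/8r^2$, with $S=\int h_{uu}d\tau$. The radial displacement
$\Delta$ obeys
$\ddot\Delta-2M\Delta/r^3=\mathcal F\equiv\frac12(\partial_eK-\dot h_{ue})$ and
gives $\frac12\mathcal F\Delta$, which I expand to second order in $2M/r^3$.

Since $\chi=h_{uu}^2-h_{ue}^2$, the local terms quadratic in $h$ cancel the
$\chi/8$ set aside above. Using $\Sigma h_{ue}=d(\partial_e\Omega)/d\tau$, with
$\Omega=r\Phi$, the total is
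\begin{equation}
kL=kL_{\rm mean}-\frac{\partial_e\Omega\,\partial_eK}\Sigma
-\frac{3y\dot r\,T\partial_e\Omega}{r\Sigma^2}
+\Big(y-\frac{2y^2}o\Big)\frac{W^2}{r^2}-\frac{T^2}2-\frac{NS^2}{r^2},
\label{Leven}
\end{equation}
where $T=\int\partial_eK\,d\tau$ and $W=\int T\,d\tau-\partial_e\Omega/\Sigma$.
Integration by parts and (\ref{lin}) give
\begin{align}
T&=\frac{\dot rK}E+\frac1{E^2}\int f\Big(fK'+\frac{yK}r\Big)dt,\nonumber\\
S&=\frac{r\dot\Phi}\Sigma+UZ\dot r
+\frac1E\int f\Big[U\Big(K+\frac{yZ}r\Big)-\frac{2\ep y\dot r^2Z}r\Big]dt .
\label{TS}
\end{align}
Here $\int dt=(\partial_t+D)^{-1}$, expanded in powers of
$D=(f/E)(\dot r\,\partial_r-Mr^{-2}\partial_{\dot r})$, with
$\partial_t^2=-\omega^2$. Second order requires up to four powers of $D$. The
same expansion gives, to the order needed,
\begin{align*}
W={}&-\Big(1+\frac{\dot r^2}2\Big)\Big[P+\frac{N(P+Z)}o\Big]
+y\Big[\frac{(n+2+\ep)P+(4+\ep)NZ}o-P-\frac{6kZ}{o^2}\Big]\\
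&+\frac{6k\dot r^2(P-3Z)}{o^2}
+\frac{\dot r}r\,\partial_t^{-1}\Big[\frac{4kZ}o-P-NZ+oZ\Big].
\end{align*}

Everything is now a bilinear in $Z$ and $P$. The averages of $ZP$ and $P^2$
follow from that of $Z^2$ by the last line of (\ref{lin}). The coefficients of
$1,y,y^2$ in $2\pi r^s\langle\cdots\rangle$ are
{\small
\begin{align*}
oZ^2:\quad&NA-\tfrac{2n+1}4;\quad
-(2n+5+2\ep)A+2n+\tfrac{11}3+\tfrac{3\ep+\eta}2;\\
&\qquad\tfrac{3n}2X+(6+10\ep+3\ep^2)A-\tfrac14(10n+33+25\ep+13\ep^2+25\eta)\\
Z^2:\quad&A;\quad1+\ep-\eta;\quad X\\
ZP:\quad&\tfrac12;\quad-\ep A-\tfrac{3+\ep-\eta}2;\quad
-X+(2\ep+\ep^2)A+1+\ep-\ep^2-4\eta\\
P^2:\quad&-NA-\tfrac{2n+3}4;\quad(2n+5+2\ep)A+\tfrac53-\tfrac{\ep+\eta}2;\\
&\qquad(1-\tfrac n2)X-(6+10\ep+2\ep^2)A+\tfrac14(6n+3+11\ep+11\ep^2+31\eta)\\
Z^2/o:\quad&\tfrac\eta2;\quad Y;\quad\eta X+(1+\ep-\eta)Y\\
ZP/o:\quad&\tfrac\eta2;\quad\tfrac12(Y-\ep+\eta);\quad
-(1+\ep)Y+\tfrac12(\ep^2-\ep+3\eta)\\
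P^2/o:\quad&A-1+\tfrac\eta2;\quad3+2\ep-2\eta-\lambda Y;\quad
-X+(2n+5+\ep)Y-\tfrac32(\ep+\ep^2+\eta)\\
Z^2/o^2:\quad&\tfrac1{6k};\quad Y_4\\
ZP/o^2:\quad&\tfrac1{3k};\quad\tfrac32Y_4-\tfrac{4+\ep}{6k}\\
P^2/o^2:\quad&\tfrac{n+4}{6k};\quad Y+(1-2n)Y_4+\tfrac{2n-5}{3k}.
\end{align*}}%
With weight $o^{-3}$ only the flat values enter. They are $a$,
$(3-\frac s2)a$ and $(3-\frac s2)^2a+1/30k$. Equation (\ref{rec}) also gives
$(8n+5)Y_4=2Y+5(2n+3+2\ep)/3k$.

It remains to multiply these series and apply (\ref{I}). The first two terms of
(\ref{Leven}) together, the third term, and the $W^2$ term give respectively
{\small
\begin{align}
&\tfrac14(3n-n^2-n^3)X-\tfrac92A+\tfrac54n^3+\tfrac{31}{24}n^2-\tfrac{55}{24}n
-\tfrac18(35+9\ep+9\ep^2+33\eta),\nonumber\\
&\tfrac32-\tfrac38\ep,\nonumber\\
&-\tfrac32A-N(3n+2)Y+N^2(5-2n)Y_4-N^2[8n^2-48n+32-(4n^2-18n+8)s]a\nonumber\\
&\qquad+\tfrac{191}{30}n+\tfrac{73}{10}-\tfrac{799}{180}\ep
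-\tfrac{10}9\ep^2+\tfrac14\eta .
\end{align}}%
In $T^2$ and $S^2$, I list separately the square of the local part of
(\ref{TS}), the cross term, and the square of the integral, with the power of
$D$ where it helps. The contributions to $\I[T^2]$ are
{\small
\begin{align}
\text{local}:\quad&-\tfrac12(5n^2+7n-1)A-\tfrac{13}4n^2-5n-\tfrac{41}{24}
+\tfrac14(\ep+\eta)\nonumber\\
\text{cross},\,D:\quad&(8n^2+10n+7)A-k(2n+3)Y+5n^2+7n+\tfrac{23}3
-\tfrac12\ep+\tfrac72\eta\nonumber\\
\text{cross},\,D^3:\quad&-(3k+2)A-\tfrac12n^2+\tfrac{11}3n-\tfrac94-\eta\nonumber\\
D^0:\quad&(\tfrac n2-n^2)X+\tfrac n2(13n+17)A-3kY+\tfrac{17}4n^2+6n
+\tfrac{91}{24}+\tfrac14(3\ep-3\ep^2-7\eta)\nonumber\\
D^2:\quad&-\tfrac32(11n^2+13n+15)A+k(6n+9)Y-6k^2Y_4\nonumber\\
&\qquad-\tfrac{13}4n^2+7n-\tfrac{79}8+\tfrac34\ep-\tfrac{45}4\eta\nonumber\\
D^4:\quad&(\tfrac{15}2k+5)A+10k^2(2-s)a-\tfrac14n^2-\tfrac{119}6n+\tfrac{65}8
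+\tfrac52\eta .
\end{align}}%
The contributions to $\I[S^2/r^2]$ are
{\small
\begin{align}
\text{local}:\quad&\tfrac32nX+(8\ep+3\ep^2)A+\tfrac n2-\tfrac{31}{12}
-\tfrac14(9\ep+13\ep^2+21\eta)\nonumber\\
\text{cross}:\quad&-2nX-(14\ep+6\ep^2)A-3NY+9+\tfrac{14}3\ep+2\ep^2+5\eta
\nonumber\\
D^0:\quad&nX+(\tfrac32+3\ep+3\ep^2)A-\tfrac n2(n+3)Y
+\tfrac14(3n+18+2\ep+2\ep^2+9\eta)\nonumber\\
D^2:\quad&(3\ep-9)A+[1-\tfrac32N(n-2)]Y+(3n^3-\tfrac12n^2-9n-\tfrac52)Y_4
\nonumber\\
&\qquad-\tfrac52n-\tfrac{21}2-4\ep+\tfrac59\ep^2-\tfrac43\eta\nonumber\\
D^4:\quad&\big[(100-219s)(n+4-\tfrac s2)^2-(480-1080s)N^2+(30-45s)k^2\big]a
\nonumber\\
&\qquad+\tfrac{15}2A-\tfrac54n-1+\tfrac{97}9\ep-\tfrac{175}{12}\eta .
\end{align}}%
Adding these with the weights in (\ref{Leven}), the pole $A$ cancels and
\begin{equation}
k\,\I_{\rm even}=-\tfrac14nkX-\tfrac32k(Y-nY_4)+Ca+\tfrac54n^3
+\tfrac{67}{24}n^2+\tfrac{929}{120}n-\tfrac{241}{30}-\tfrac{527}{40}\ep .
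\end{equation}
At $s=0$, $C=-N(30n^4+78n^3-380n^2-176n+1152)$. For $l>2$ one has
$a=1/[15k(n-2)]$. Inserting (\ref{XY}) for each parity then gives
\begin{align}
\I_--\Pi_-={}&\frac{7\lambda}{64}+\frac{37}{256}-\frac7{2\lambda}
-\frac2{\lambda^2}+\frac{3375}{512}\,\frac{2+\hat\zeta}{4\lambda-3}\nonumber\\
&-\frac{240\lambda^2-92\lambda-101}{512}\,\hat\zeta
+\frac{\lambda(\lambda-2)}4\zeta_3,\label{so}\\
\I_{\rm even}-\I_-={}&-\frac92\hat\zeta-\frac{15}2\,\frac{2+\hat\zeta}{4\lambda-3}
-\frac{11}{6\lambda}+\frac7{2\lambda^2}\nonumber\\
&+\frac{121}{10(\lambda-2)}-\frac9{2(\lambda-2)^2}-\frac{64}{15(\lambda-6)}.
\label{se}
\end{align}
Both fall as $\lambda^{-2}$, so the two parities approach the same polynomial
$\Pi_-$.

The sums over $l\ge2$ are done by parts. Stop at $l_{\max}$, put
$H=\sum1/l$ and $z_0=\pi^2/6-1$, and omit positive powers of $l_{\max}+1$,
which cancel in the total. Then
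\begin{gather*}
\textstyle\sum\zeta_2=1-2z_0+H,\qquad
\sum\lambda\zeta_2=-\frac{11}{18}-2z_0-\frac13H,\qquad
\sum\lambda^2\zeta_2=\frac{46}{225}-4z_0+\frac2{15}H,\\
\textstyle\sum(2l+1)\lambda(\lambda-2)\zeta_3=\frac{14}9+\frac43H,\qquad
\sum\frac{4l+2+\zeta_2}{4\lambda-3}=H+\frac2{15}z_0-\frac15 .
\end{gather*}
The rational terms are summed by partial fractions. With weight $2l+1$,
(\ref{so}) sums to $2z_0-\frac{83}{90}$. Equation (\ref{se}) sums to
$8z_0-\frac{11}{450}$ if its last term is left out at $l=2$.

At $l=2$ the rest of (\ref{se}) still contains the regular part of $Ca/k$ at
$n=2$, which is $\frac{26}{15}$. This must be replaced by the regulated value,
for which $C=-1152+1224s$ and, from (\ref{w0}),
$a=\frac2{225}(\frac1s+\frac{77}{40}-\gamma_E-\ln2)$. Write $-1/s=\ln\Lambda$
and restore the factor $r^{-s}$. The five $l=2$ modes then add
\begin{equation}
\tfrac{128}{15}\ln(2e^{\gamma_E}\Lambda r)-\tfrac{1202}{75}. \label{l2}
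\end{equation}

The weight $\omega^s$ is not a covariant ultraviolet regulator, so the mode sum
must now be related to the covariantly renormalized theory. Use background
de~Donder gauge, and regulate by appending a non-integer number of flat
dimensions. Each partial wave, including $l=0$ and $1$, is a set of
two-dimensional fields with mass near $\sqrt\lambda/r$. Let $\Gamma_l$ be its
effective action, renormalized covariantly at the scale $1/r$.

The expansion at large $l$ is an expansion at large mass. Its terms are
therefore local and covariant in two dimensions. Only those with at most four
derivatives, or two on the worldline, can make the sum diverge. The regulator
multiplies them by a non-integer power of $r$, so the total pole is accompanied
by $\ln r$. The renormalized action thus differs from $\sum(2l+1)\Gamma_l$ by
local terms of this kind, and by $\ln r$ times the density of the
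four-dimensional divergence.

The local terms do not contribute to $\I$. On the worldline they are at most of
first order. In the bulk, use the vacuum equations through local field
redefinitions, which only generate more such worldline terms. What remains is
$\int\!\sqrt{-g}\,(\nabla r)^{2j}/r^2$ with $j=0,1,2$. These have
$\varrho\propto f^j/r^2$ and $\vartheta=2(j-1)\varrho$, for which (\ref{mean})
vanishes. It follows also that $\I[\Gamma_l]$ falls as $\lambda^{-2}$.

The logarithm does contribute. On shell the divergence is the Gauss--Bonnet
density $E_4$, with $212$ times the coefficient for a scalar [10]. The term in
the action is $(212/2880\pi^2)\int\!\sqrt{-g}\,E_4\ln r$. Varying it gives
$2\pi r^2\varrho=\frac{424}{45}(5y^2-2y)$ and
$2\pi r^3\delta'=-\frac{424}{45}y$, and hence $\I=-\frac{212}{45}$.

Finally, compare $\Gamma_l$ with its value under the regulator $\omega^s$. The
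latter is a sum of forward scattering amplitudes, in which unphysical modes
cancel against ghosts at each frequency [11]. It gives $\I_{\rm even}+\I_-$ for
$l\ge2$ and zero for $l<2$. The difference between the two regulators comes from
the short-distance singularity in two dimensions. It is a sum over field
components, and is linear in the diagonal entries of their potential. For
$l\ge2$ it is therefore linear in $\lambda$. Since $\I[\Gamma_l]\to0$, it must
equal $-\Pi_-$ for each parity.

For $l<2$ the same expression holds once the absent components are removed. At
$l=0$ these are the components with a vector or traceless tensor index on the
sphere. They make up two copies of the odd sector, so nothing is left. At $l=1$
they are the two traceless angular components, each with the operator of a
scalar at $\lambda=0$. The three $l=1$ waves thus give
$6[\Pi_+(0)-\Pi_-(2)]=6$.

This procedure can be tested on an antisymmetric tensor field, which must exert
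the same force as a scalar. Its absent components at $l=0$ add
$2[\Pi_+(0)-\Pi_-(2)]=2$. Its Gauss--Bonnet coefficient is $91$ instead of $1$
[12], which adds $-90/45$. The two cancel, as required.

Collecting the pieces,
\[
\I=2\big(2z_0-\tfrac{83}{90}\big)+\big(8z_0-\tfrac{11}{450}\big)
-\tfrac{1202}{75}-\tfrac{212}{45}+6+\tfrac{128}{15}\ln(2e^{\gamma_E}\Lambda r),
\]
and (\ref{B}) gives
\begin{equation}
B=\frac{64}{15}\ln(2e^{\gamma_E}\Lambda r)+\pi^2+\frac{5359}{300}. \label{Bfinal}
\end{equation}

The mass ratio is restored by an argument from the classical two-body problem
[13]. At fixed impact parameter and relative Lorentz factor $E$, each worldline
diagram is a monomial in the masses. At orders $G^2\hbar$ and $G^3\hbar$ the
impulse is therefore proportional to $m_1m_2$ and to $m_1m_2M$. Each term in the
scattering angle then equals its test-particle value times $\mathcal E/M$, where
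$\mathcal E=M[1+\frac12\nu(E^2-1)+\cdots]$ is the total energy.

In isotropic coordinates write $\mathbf p^2=p_\infty^2(1+\sum f_j/\bar r^j)$. The
two terms in the angle are proportional to the quantum parts of $f_3$ and of
$f_4+f_1f_3$ [14]. Since $f_1\simeq2\mathcal E/(E^2-1)$, at low velocity $f_4$
differs from its test-particle value by $-\nu Mf_3$. For the test particle
$r\simeq\bar r+M$ and $\delta\mathbf p^2=2\mu^2(1+2M/\bar r)L$. Dropping the bar
from now on,
\[
\delta\mathbf p^2=\frac{2\mu^2}\pi\Big\{\frac M{\mathcal E}\,\frac{FM}{r^3}
+\Big[B-\frac{41}{10}(1+\nu)\Big]\frac{M^2}{r^4}\Big\}.
\]
With $v=|\mathbf p|/\mu$, the classical Hamiltonian in these coordinates is [15]
\[
\frac{H_0}\mu=\frac{v^2}2-\frac Mr-\frac{1-3\nu}8v^4-\frac{(3+2\nu)Mv^2}{2r}
+\frac{(1+\nu)M^2}{2r^2}+\cdots .
\]
The quantum potential is
$-\delta\mathbf p^2\,\partial H_0/\partial\mathbf p^2$, evaluated at
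$E^2-1=v^2-2M/r$. In ordinary units it is
\begin{equation}
\boxed{\begin{aligned}
V_\hbar=-\frac{G^2\hbar m_1m_2}{\pi c^3r^3}\Big\{&\frac{41}{10}
+\Big(\frac{649}{60}+\frac{41\nu}{10}\Big)\frac{\mathbf p^2}{\mu^2c^2}\\
&+\frac{GM}{rc^2}\Big[\frac{64}{15}\ln\frac{2e^{\gamma_E}\Lambda r}c
+\pi^2-\frac{2427}{100}-\frac{41\nu}5\Big]\Big\}.
\end{aligned}} \label{V}
\end{equation}
The first line is the known one-loop potential, and the second line is new.

The scale $\Lambda$ must cancel against the gravitons with $\omega\sim v/r$.
These couple to the traceless quadrupole moment $Q_{ij}$. As in Bethe's
treatment of the Lamb shift [16], second-order perturbation theory shifts a
level by
\begin{equation}
-\frac G{5\pi c^5}\sum_\alpha|Q_\alpha|^2\,
\mathrm{Re}\!\int_0^\infty\frac{\omega^{5+s}\,d\omega}{\omega+\omega_\alpha}
=\frac G{5\pi c^5}\sum_\alpha|Q_\alpha|^2\omega_\alpha^5
\ln\frac\Lambda{|\omega_\alpha|}. \label{bethe}
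\end{equation}
The sum runs over transitions out of the level, with signed frequencies
$\omega_\alpha$. The coefficient of $\ln\Lambda$ is a double commutator, which
to first order in $\hbar$ is a Poisson bracket:
\[
\sum_\alpha|Q_\alpha|^2\omega_\alpha^5
=\frac\hbar2\big\langle\{\ddot Q_{ij},\dddot Q_{ij}\}\big\rangle
=\frac{4\hbar\mu}3\Big\langle\frac{11G^2M^2}{r^4}
+\frac{5GM(v^2-3\dot r^2)}{r^3}\Big\rangle
=\frac{64}3\Big\langle\frac{\hbar\mu G^2M^2}{r^4}\Big\rangle .
\]
The last step uses $\langle d(\dot r/r^2)/dt\rangle=0$. So $\Lambda$ cancels
between (\ref{V}) and (\ref{bethe}) for every bound orbit. This Newtonian
calculation confirms the coefficient $64/15$ independently of the mode sum. The
cancellation of $A$ for each $l$, and of the $1/\lambda$ term for each parity,
are further checks that were not imposed.

For a circular orbit the sum (\ref{bethe}) can be done in closed form. Let
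$\mathcal N$ be the principal action, so that the orbital frequency is
$\omega_0\propto\mathcal N^{-3}$, the semimajor axis is
$r_0\propto\mathcal N^2$, and the eccentricity obeys $e^2=1-J^2/\mathcal N^2$.
Consider the harmonic of $Q$ with frequency $j\omega_0>0$ that changes $J$ by
$j'\hbar$. Its upward and downward transitions combine to give
\[
\hbar\,(j\partial_{\mathcal N}+j'\partial_J+j'/J)
\big[\,|Q_{jj'}|^2(j\omega_0)^5\ln(\Lambda/j\omega_0)\big],
\]
where $j'/J$ accounts for the degeneracy of the final states. Through order
$e^2$, the values of $|Q_{jj'}|^2/\mu^2r_0^4$ are $e^2/6$, $9e^2/4$,
$(1-5e^2)/4$ and $e^2/4$ for $(j,j')=(1,0),(1,2),(2,2),(3,2)$. As $e\to0$,
(\ref{bethe}) becomes
\[
\frac{G^3\hbar\mu M^2}{\pi c^5r_0^4}\Big[\frac{64}{15}\ln\frac\Lambda{\omega_0}
+\frac{48}5+\frac{96}5\ln2-\frac{243}{10}\ln3\Big].
\]
Put $x=(Gm_1m_2/cJ)^2$. The circular orbit of $H_0$ has
$GM/rc^2=x[1+(4+\frac12\nu)x]$. Adding (\ref{V}) on this orbit, the shift in
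energy at fixed action variables is
\begin{equation}
\boxed{\begin{aligned}
\delta\mathcal E=-\frac{\hbar\mu c^3x^3}{\pi GM^2}\Big\{\frac{41}{10}
+x\Big[&\frac{32}{15}\ln x+\frac{1961}{75}+\pi^2+\frac{41\nu}{20}\\
&+\frac{64}{15}\gamma_E-\frac{224}{15}\ln2+\frac{243}{10}\ln3\Big]
+\cdots\Big\}.
\end{aligned}} \label{circ}
\end{equation}
The square bracket is approximately $54.82+2.05\nu+2.13\ln x$. It depends
neither on the coordinates nor on how a potential is defined.

Like the leading correction, this one is far too small to observe. Its interest
is that the effective theory still gives a prediction with no free parameter at
two loops. It also shows that beyond the leading term a potential alone is not
enough, because the quantum energy depends logarithmically on the orbital
frequency. The same thing happens for heavy quarks [17], and it has a classical
counterpart in the gravitational tail effect [18]. The calculation does not give
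the full velocity dependence at order $G^3\hbar$, and it leaves out spin and
other massless fields.

\vspace{12pt}
\noindent{\bf References}
\begin{enumerate}\small\itemsep0pt
\item J.F. Donoghue, {\em Phys. Rev. Lett.} {\bf 72}, 2996 (1994); {\em Phys.
Rev.} {\bf D50}, 3874 (1994); ``Gravity and effective field theory: a talk for
phenomenologists'' (1995).
\item N.E.J. Bjerrum-Bohr, J.F. Donoghue and B.R. Holstein, {\em Phys. Rev.}
{\bf D67}, 084033 (2003), hep-th/0211072.
\item I.B. Khriplovich and G.G. Kirilin, {\em JETP} {\bf 98}, 1063 (2004).
\item N.E.J. Bjerrum-Bohr, P.H. Damgaard, L. Plant\'e and P. Vanhove,
arXiv:2105.05218.
\item C.R.T. Jones, S. Paranjape and M. Skowronek, arXiv:2608.29402.
\item M. Beneke and V.A. Smirnov, {\em Nucl. Phys.} {\bf B522}, 321 (1998).
\item T. Regge and J.A. Wheeler, {\em Phys. Rev.} {\bf 108}, 1063 (1957);
F.J. Zerilli, {\em Phys. Rev. Lett.} {\bf 24}, 737 (1970).
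\item K. Martel and E. Poisson, {\em Phys. Rev.} {\bf D71}, 104003 (2005);
H. Kodama and A. Ishibashi, {\em Prog. Theor. Phys.} {\bf 110}, 701 (2003).
\item L. Hostler, {\em J. Math. Phys.} {\bf 5}, 591 (1964).
\item S.M. Christensen and M.J. Duff, {\em Nucl. Phys.} {\bf B170}, 480 (1980).
\item R.P. Feynman, {\em Acta Phys. Pol.} {\bf 24}, 697 (1963).
\item M.J. Duff and P. van Nieuwenhuizen, {\em Phys. Lett.} {\bf B94}, 179
(1980).
\item T. Damour, {\em Phys. Rev.} {\bf D102}, 024060 (2020).
\item G. K\"alin and R.A. Porto, {\em JHEP} {\bf 01}, 072 (2020).
\item C. Cheung, I.Z. Rothstein and M.P. Solon, {\em Phys. Rev. Lett.}
{\bf 121}, 251101 (2018).
\item H.A. Bethe, {\em Phys. Rev.} {\bf 72}, 339 (1947).
\item T. Appelquist, M. Dine and I.J. Muzinich, {\em Phys. Rev.} {\bf D17},
2074 (1978).
\item R.A. Porto, {\em Phys. Rev.} {\bf D96}, 024063 (2017), arXiv:1703.06434.
\end{enumerate}
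\end{document}
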